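\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\f}{\mathbb{F}}
\newcommand{\KR}{\mathit{KR}}
\newcommand{\AKR}{\mathit{AKR}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sL}{\mathscr{L}}
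\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\st}[1]{\langle #1\rangle}
\newcommand{\RG}{R\Gamma_c}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{sp}

\title{Localization in Khovanov--Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Smith inequalities for the colored $\mathfrak{sl}_N$ Khovanov--Rozansky homology of links of prime-power period, for every $N$. When the period is at least $N$, the homology of the periodic link has rank at least that of the annular homology of its quotient, and this threshold is sharp for odd periods. The proof expresses Khovanov--Rozansky homology as the cohomology of a sheaf on a finite-dimensional space, to which classical Smith theory applies.
\end{abstract}
\maketitle

\tableofcontents

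\section{Introduction}

\subsection{Motivation}

Khovanov and Rozansky \cite{KR} categorified the $\mathfrak{sl}_N$ link polynomial by a homology theory $\KR_N$, which for $N=2$ is Khovanov homology. Using foams, it can be defined with any coefficients, and for links whose components are colored by exterior powers \cite{QR1,RW,ETW}. There is also a version $\AKR_N$ for links in the thickened annulus, due to Asaeda--Przytycki--Sikora \cite{APS} for $N=2$ and to Queffelec--Rose \cite{QR2} in general; see also \cite{Akh}.

This paper concerns the behavior of these theories under cyclic branched covers. A link $\tilde L\subset S^3$ is \emph{$q$-periodic} if it is invariant under a rotation of order $q$ about a disjoint unknotted axis. The quotient $L$ is an annular link. We always orient and color $\tilde L$ by lifting an orientation and a coloring of $L$. Our first application is the following.

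\begin{thm}\label{thm:main}
Let $q=p^r$ for a prime $p$, and let $\tilde L$ be a colored $q$-periodic link with quotient $L$. For every $N\geq 1$,
\begin{align*}
\dim \KR_N(\tilde L;\f_p)&\geq \dim \KR_N(L;\f_p),\\
\dim \AKR_N(\tilde L;\f_p)&\geq \dim \AKR_N(L;\f_p).
\end{align*}
If $q\geq N$, then moreover
\begin{equation}\label{eq:strong}
\dim \KR_N(\tilde L;\f_p)\geq \dim \AKR_N(L;\f_p).
\end{equation}
For every odd $q$ with $1<q<N$, inequality \eqref{eq:strong} fails for the torus knot $T(2,q)$.
\end{thm}

For $N=2$ the condition $q\geq N$ always holds, and \eqref{eq:strong} is the inequality for even Khovanov homology proved by Stoffregen--Zhang \cite{SZ} and by Borodzik--Politarczyk--Silvero \cite{BPS}, following work of Zhang \cite{Zh}. Both proofs apply Smith theory to the Khovanov homotopy type, a tool we do not have for larger $N$.

For $N\geq3$, the closest earlier results known to us are these. Borodzik--Politarczyk--Yozgyur \cite{BPY} constructed an action of the cyclic group on $\KR_N(\tilde L)$. On the symplectic side, Seidel--Smith \cite{SS} proved a localization theorem for $N=q=2$. It was extended to $N=2$ and odd primes by Bao--Lawson--Mak \cite{BLM}, and to $q=2$ and all $N$ by Alishahi--Hendricks--Mak \cite{AHM}. The symplectic theories are only conjectured to agree with $\KR_N$ in positive characteristic, and \cite{AHM} leaves open how to obtain an annular version of their theorem. To our knowledge, all three inequalities of Theorem \ref{thm:main} are new for $N\geq 3$.

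\subsection{Results}

Throughout, $k=\overline{\f}_p$; extending scalars from $\f_p$ to $k$ changes no dimensions. In Section \ref{sec:kr} we attach to each $N\times N$ matrix $e$ over $k$ a homology theory $\KR_e$ of annular links, in which a dot on an essential circle acts by $e$. If $J$ is the nilpotent Jordan block of size $N$, then
\[
\KR_J(L)=\KR_N(L;k),\qquad \KR_0(L)=\AKR_N(L;k),
\]
and for every nilpotent $e$,
\begin{equation}\label{eq:semi}
\dim \KR_0(L)\geq \dim \KR_e(L)\geq \dim \KR_J(L).
\end{equation}
In characteristic zero, such theories were introduced by Queffelec--Rose--Sartori \cite{QRS} and studied further by Gorsky--Wedrich \cite{GW}. Our main result says that passing to the quotient link raises the matrix to the $q$th power.

\begin{thm}\label{thm:submain}
Let $q=p^r$, and let $\tilde L$ be a colored $q$-periodic link with quotient $L$. For every nilpotent $N\times N$ matrix $e$ over $k$,
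\[
\dim \KR_e(\tilde L)\geq \dim \KR_{e^q}(L).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first inequality follows from the case $e=J$ and \eqref{eq:semi}. The second is the case $e=0$. If $q\geq N$ then $J^q=0$, which gives \eqref{eq:strong}. The last assertion is Proposition \ref{prop:sharp}.
\end{proof}

Our results concern total dimensions. We do not generalize the statements of \cite{SZ} about quantum gradings, spectra, or odd Khovanov homology.

\subsection{Techniques}

Cutting $L$ open gives a complex $X$ of Soergel bimodules, and its $p$-fold cover is described by $X^{\otimes p}$. By the work of Taylor \cite{Tay} and Eberhardt--Eteve \cite{EE}, which extends that of Bezrukavnikov--Riche \cite{BR}, $X$ determines a complex of sheaves $\cK(X)$ on $GL_n(\CC)$, and tensor product becomes convolution.

The main work is to recover $\KR_e$ from $\cK(X)$. We use the space of pairs consisting of an invertible matrix and an invariant $\RR$-filtration of $\CC^n$. Such a pair has a joint spectrum in $\CC^*\times\RR$. We require the spectrum to lie on a branched surface $M$, carrying a rank one local system whose twisted Alexander module is $k^N$ with deck transformation $1+e$. Theorem \ref{thm:model} says that the cohomology of $\cK(X)$ on this space computes $\KR_e$. To prove it we compute only its value on the identity web and its dimension on the other webs. A rigidity statement, Proposition \ref{prop:rigid}, then identifies all the foam maps.

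For a $p$-fold convolution, the relevant space has a cyclic symmetry. On the fixed set, $M$ is replaced by its preimage under the $p$th power map of $\CC^*$. The deck transformation is therefore replaced by $(1+e)^p=1+e^p$.

Several of these ideas have antecedents. Lipshitz--Treumann \cite{LT} obtained rank inequalities by rotating a cyclic tensor power of a bimodule, and Treumann \cite{Tr} developed Smith theory for constructible sheaves. Bezrukavnikov--Tolmachov \cite{BT} described triply graded homology in characteristic zero by monodromic sheaves. Our branched surfaces are a substitute for Laumon's sheaf \cite{Lau}, and the reduction to codimension one in Proposition \ref{prop:rigid} is a standard device of Soergel theory.

\section{Khovanov--Rozansky homologies and periodic links}\label{sec:kr}

In this section we fix notation for foams and define $\KR_e$. We ignore the quantum grading and overall homological shifts.

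\subsection{Webs and foams}

We use the $\mathfrak{gl}_N$ foams of Robert--Wagner. A \emph{coloring} of a web assigns an $a$-element subset of $\{1,\dots,N\}$ to each edge labeled $a$, so that at each vertex the thick edge carries the disjoint union of the other two subsets. Let $d(\Gamma)$ be the number of colorings of a closed web $\Gamma$. The following facts hold over $\ZZ$; see \cite{RW,ETW} and the summary in \cite[Section 2]{W1}.

\begin{enumerate}[leftmargin=*,label=(F-\arabic*)]
\item\label{F1} The state space $\st\Gamma$ is free of rank $d(\Gamma)$ over $\ZZ[t_1,\dots,t_N]^{S_N}$. Disjoint unions go to tensor products, and gluing foams along $\Gamma$ gives a perfect pairing. A closed foam evaluates to a sum over its colorings, in which a decoration on a facet colored $I$ contributes its value at $(t_i)_{i\in I}$.
\item\label{F2} The state space of a circle labeled $a$ is the ring of symmetric polynomials in $x_1,\dots,x_a$, modulo those vanishing at every $a$-element subset of $\{t_1,\dots,t_N\}$. The Schur polynomials fitting in an $a\times(N-a)$ box form a basis.
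\item\label{F3} The Murakami--Ohtsuki--Yamada (MOY) relations hold as direct sum decompositions.
\item\label{F4} A diagram of a tangled web has a complex, built from the Rickard complexes of its crossings. Up to homotopy and shift, it is invariant under Reidemeister moves, fork slides and fork twists, by local equivalences. The complex of a crossing involving the label $N$ is a single web.
\end{enumerate}

For a ring $\Lambda$ and a monic $f\in\Lambda[x]$ of degree $N$, write $\st\Gamma_f$ for the specialization in which $\prod(x-t_i)$ becomes $f$. A dot $x$ on an edge labeled $1$ satisfies $f(x)=0$. Applying $\st{-}_{x^N}$ to the complex of a link and taking homology gives $\KR_N$.

\subsection{Annular diagrams}

An annular web or diagram is \emph{braid-like} if it runs everywhere in the positive angular direction. The next lemma is the usual device for putting a tangle in ladder form \cite{QR1,QR2}.

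\begin{lem}\label{lem:ladder}
Let $D$ be an annular diagram of a tangled web. There are $b\geq0$ and a braid-like diagram $D^+$ with the following property. For every $m\geq1$, the $m$-fold cover of $D^+$, and the $m$-fold cover of $D$ surrounded by $b$ essential circles labeled $N$, have equivalent complexes of annular foams. If $D$ has no crossings, the complex of $D^+$ is a single web.
\end{lem}

\begin{proof}
Isotope $D$ to be braid-like except along $b$ backward arcs, each of angular length less than $2\pi$ and free of crossings and vertices. Add $b$ forward circles labeled $N$, and slide one beneath $D$ to run alongside each arc. By an MOY relation, a backward $a$-edge beside a forward $N$-edge may be fused into a forward $(N-a)$-edge. Do this along each arc. After Reidemeister and fork moves near its ends, its two turning points become a split and a merge, so the diagram is braid-like. Every move used is an isotopy or is supported in a disk, and hence lifts to every cover. Each added circle lifts to a single circle, and each new crossing involves the label $N$.
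\end{proof}

We also use the annular evaluation algorithm of Queffelec--Rose. It involves only isotopies and the isomorphisms \ref{F3}, so it applies over $\ZZ$.

\begin{lem}[{\cite[Lemma 5.2]{QR2}; see also \cite[Section 2]{KRW}}]\label{lem:qr}
Every braid-like annular web is a direct summand of a direct sum of unions of concentric forward circles.
\end{lem}

\subsection{The homology attached to a matrix}

Let $\g$ be the space of $N\times N$ matrices over $k$, and let $\cO=k[\g]$. Let $x$ act on $\mathsf E=\cO^N$ by the universal matrix, with characteristic polynomial $f$. A matrix is \emph{regular} if it has a cyclic vector. The regular locus $\g^{\mathrm{reg}}$ has complement of codimension at least two. It is covered by the affine open sets $\g_v$ on which a given $v\in k^N$ is cyclic.

\begin{construction}
Let $\Gamma$ be an annular web, and choose a radial ray transverse to it. On $\g_v\cap\g_{v'}$ we have $v'=g(x)v$ for a unique unit $g$ modulo $f$. Let $\mathrm{Nm}(g)$ be the endomorphism of $\st\Gamma_f$ which decorates an edge labeled $a$ by $\prod_{j=1}^a g(x_j)^{\pm1}$ at each of its intersections with the ray, the sign being that of the intersection.

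On a coloring, this decoration has the value $\prod_i g(t_i)^{\mu_i}$, where $\mu_i$ is the winding number of the cycle of edges containing the color $i$. These winding numbers agree at the two ends of a colored annular foam. By \ref{F1}, it follows that $\mathrm{Nm}(g)$ is well-defined, is multiplicative in $g$, and commutes with annular foams.

Glue copies of $\st\Gamma_f$ over the sets $\g_v$, identifying a section $s$ in the chart $v'$ with $\mathrm{Nm}(g)s$ in the chart $v$. This gives a vector bundle on $\g^{\mathrm{reg}}$, functorially in $\Gamma$. Let $\cP(\Gamma)$ be its $\cO$-module of sections. For a matrix $e$ over a $k$-algebra $\Lambda$, put $\cP_e(\Gamma)=\cP(\Gamma)\otimes_\cO\Lambda$.
\end{construction}

\begin{prop}\label{prop:P}
\begin{enumerate}[leftmargin=*]
\item The functor $\cP$ takes concentric forward circles labeled $a_1,\dots,a_m$ to $\bigotimes_j\bigwedge^{a_j}\mathsf E$, with decorations acting through $x$.
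\item Each $\cP(\Gamma)$ is finitely generated and projective of rank $d(\Gamma)$.
\item For $e\in\g$, the functor $\cP_e$ depends up to isomorphism only on the conjugacy class of $e$. Also $\cP_J\cong\st{-}_{x^N}$.
\end{enumerate}
\end{prop}

\begin{proof}
Symmetric polynomials in $a$ variables act on $\bigwedge^a\mathsf E$. In the chart $v$, send a decoration $s$ of the $a$-circle to $s\cdot(v\wedge xv\wedge\dots\wedge x^{a-1}v)$. Diagonalizing $x$ at the generic point shows that this is well-defined. It takes the Schur basis of \ref{F2} to the basis of wedges of the vectors $x^jv$, so it is an isomorphism. It respects the gluing, and (1) follows from Hartogs' lemma.

In particular, circles labeled $N$ give trivial line bundles. Thus Lemmas \ref{lem:ladder} and \ref{lem:qr} reduce (2) to (1). For (3), conjugation by $\gamma\in GL_N(k)$ takes the chart $v$ to the chart $\gamma v$, and preserves $f$ and the transition maps. Finally, $J$ lies in one of the charts.
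\end{proof}

\begin{defn}
For a colored annular link $L$ and $e\in\g$, let $\KR_e(L)$ be the homology of $\cP_e$ applied to the complex of $L$. Put $\AKR_N(L;k)=\KR_0(L)$.
\end{defn}

These are annular link invariants by \ref{F4}, and $\KR_J(L)=\KR_N(L;k)$. Since $\cP$ gives a bounded complex of vector bundles on $\g$, the function $e\mapsto\dim\KR_e(L)$ is upper semicontinuous. A nilpotent $e$ lies in the orbit closure of $J$ and has $0$ in its own orbit closure. This proves \eqref{eq:semi}.

\begin{rmk}
The functor $\cP_0$ sends essential circles to exterior powers of $k^N$, and decorations of positive degree on them to zero. It sends the rotationally symmetric merge and split foams to the product and coproduct of the exterior algebra, up to sign. This is the evaluation that defines annular Khovanov--Rozansky homology in \cite{QR2}. For $N=2$ it gives the theory of \cite{APS} used in \cite{SZ}.
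\end{rmk}

\section{Soergel categories and functors}

In this section we show that the functor $\cP_e$ is determined by very little data, provided that $e$ varies in a sufficiently generic family.

\subsection{The Soergel category}

Let $R=\ZZ[x_1,\dots,x_n]$. A braid-like web in a rectangle, with total label $n$, defines a singular Bott--Samelson bimodule over two partially symmetric subrings of $R$. The elementary braid-like foams (decorations, digon cups and caps, zips, unzips and associativity foams) define bimodule maps. Let $\cB_n$ be the additive $\ZZ$-linear $2$-category generated by these bimodules and maps.

By \cite{KRW}, a combination of braid-like foams gives the zero bimodule map exactly when it vanishes as a $\mathfrak{gl}_N$ foam for every $N$. That theorem is stated over $\mathbb Q$, which suffices because bimodules and state spaces are torsion-free. Consequently $\cB_n$ maps to $\mathfrak{gl}_N$ foams, with labels exceeding $N$ sent to zero, and the braid-like MOY isomorphisms and the Rickard complexes are defined in $\cB_n$. If the two ends of $X$ agree, we write $\st X_f$, $\cP_e(X)$ and $d(X)$ for the values on its annular closure.

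Let $\cS_n$ be the monoidal category of those $1$-morphisms of $\cB_n$ whose boundary labels all equal $1$. Its unit $\one$ has endomorphism ring $R$. It contains the self-dual objects $b_i=R\otimes_{R^{s_i}}R$, whose products we call \emph{Bott--Samelson webs}. By the digon and square relations, every object of $\cS_n$ is a summand of a sum of Bott--Samelson webs.

\subsection{Rigidity of functors}

Any additive functor $\Phi$ from $\cS_n$ to modules comes with natural maps
\[
\Hom(\one,X)\otimes_R\Phi(\one)\xrightarrow{\ \alpha\ }\Phi(X)\xrightarrow{\ \beta\ }\Hom_R\big(\Hom(X,\one),\Phi(\one)\big).
\]
The composite $\beta\alpha$ depends only on the $R$-module $\Phi(\one)$.

\begin{lem}\label{lem:full}
Let $\kappa$ be a field, $f\in\kappa[x]$ monic of degree $N$, and $\Phi=\st{-}_f$. Then $\alpha$ is surjective and $\beta$ is injective.
\end{lem}

\begin{proof}
The space $\st X_f$ is the space $\Hom_f(\one,X)$ of morphisms in the foam category. Call $X$ \emph{good} if $\Hom(\one,X)$ spans it. Goodness passes to sums and summands. Since monoidal functors preserve duals, $b_iX$ is good if and only if $Xb_i$ is.

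We show by induction on $n$ that all objects are good. Distant $b_i$ commute, $b_ib_i\cong b_i^{\oplus2}$, and $b_ib_{i-1}b_i$ is a summand of $b_{i-1}b_ib_{i-1}\oplus b_i$. By the usual induction for Markov traces, every Bott--Samelson web is therefore a summand of a sum of webs containing $b_{n-1}$ at most once. After rotating, it remains to treat $X'\sqcup\one$ and $(X'\sqcup\one)b_{n-1}$, for $X'$ on $n-1$ strands.

The first is good because its state space is $\st{X'}_f\otimes\kappa[x_n]/f(x_n)$. On this space, a zip followed by an unzip acts by $\pm(x_{n-1}-x_n)$. This operator has cokernel $\st{X'}_f$, and so has rank $(N-1)d(X')$. That number is also $d((X'\sqcup\one)b_{n-1})$. Hence the zip is surjective, and the second web is good.

This proves that $\alpha$ is surjective. By duality, $\Hom(X,\one)$ spans $\Hom_f(X,\one)$. The pairing in \ref{F1} is perfect, so $\beta$ is injective.
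\end{proof}

\begin{prop}\label{prop:rigid}
Let $\Lambda$ be a normal noetherian domain over $k$. Let $e$ be an endomorphism of $E=\Lambda^N$ which is regular over the residue field of every prime of height at most one. Let $\Phi$ be an additive functor from $\cS_n$ to finitely generated projective $\Lambda$-modules such that
\begin{enumerate}[leftmargin=*]
\item $\Phi(\one)\cong E^{\otimes n}$, with $x_i$ acting by $e$ on the $i$th factor, and
\item $\Phi(X)$ has rank $d(X)$ for every Bott--Samelson web $X$.
\end{enumerate}
Then $\Phi$ is naturally isomorphic to $\cP_e$.
\end{prop}

\begin{proof}
It suffices to construct the isomorphism on the full subcategory of Bott--Samelson webs. Let $\mathfrak q$ have height at most one and residue field $\kappa$, so that $E\otimes\kappa\cong\kappa[x]/f$ for some $f$. The functors $\Phi\otimes\kappa$ and $\st{-}_f$ have isomorphic values on $\one$. By Lemma \ref{lem:full}, the map $\beta\alpha$ for $\Phi\otimes\kappa$ has rank $d(X)$, which is the dimension of $\Phi(X)\otimes\kappa$. Thus, for $\Phi\otimes\kappa$, the map $\alpha$ is surjective and $\beta$ is injective.

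Taking $\mathfrak q=0$, we see that $\beta$ embeds $\Phi(X)$ in the torsion-free module $\Hom_R(\Hom(X,\one),E^{\otimes n})$. Let $I(X)$ be the image of $\beta\alpha$ in this module. By Nakayama's lemma, $\beta\Phi(X)_{\mathfrak q}=I(X)_{\mathfrak q}$. Since $\Lambda$ is normal and $\Phi(X)$ is projective,
\[
\beta\Phi(X)=\bigcap_{\operatorname{ht}\mathfrak q\leq1}I(X)_{\mathfrak q}.
\]
The right side is a functor of $X$ which depends only on $(E,e)$. By Proposition \ref{prop:P}, the same argument applies to $\cP_e$.
\end{proof}

\section{Realizations of Soergel bimodules}

In this section we express $\cP_e$ as sheaf cohomology. Sheaves are taken in the classical topology and may have infinite-dimensional stalks. Functors are derived unless we say otherwise.

\subsection{Monodromic sheaves}

Let $G=GL_n(\CC)$, with upper triangular subgroup $B=TU$ and Weyl group $W$. We regard $w\in W$ as a permutation matrix and write $|w|$ for its length. On bounded complexes of sheaves of $k$-vector spaces on $G$, define
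\[
K*K'=m_!(K\boxtimes K')[n^2],
\]
where $m$ is multiplication. Call $K$ \emph{monodromic} if its cohomology sheaves are locally constant on each cell $BwB$. Such a complex is equivariant for the left and right actions of the contractible group $U$.

The universal cover of $BwB$ is $\CC^{|w|+\dim B}$. Let $\Delta_w$ be the $!$-pushforward to $G$ of its constant sheaf, shifted by $[|w|+n]$. Deck transformations give $\End(\Delta_1)=k[z_1^{\pm1},\dots,z_n^{\pm1}]$.

\begin{thm}[Taylor, Eberhardt--Eteve]\label{thm:hecke}
We have $\Delta_v*\Delta_w\cong\Delta_{vw}$ whenever $|vw|=|v|+|w|$. There is a monoidal triangulated functor $\cK$ from the homotopy category $K^b(\cS_n)$ to monodromic complexes with the following properties.
\begin{enumerate}[leftmargin=*]
\item $\cK(\one)=\Delta_1$ and $\cK(x_i)=z_i-1$.
\item For $s=s_i$, the complex $\Xi_s=\cK(b_i)$ fits into an exact triangle $\Delta_s\to\Xi_s\to\Delta_1$, and $\Xi_s*\Delta_s\cong\Xi_s$.
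\end{enumerate}
\end{thm}

The formulas for $\Delta_w$ and $\Xi_s$ are in \cite[Sections 2 and 4]{Tay}. To obtain $\cK$, invert the elements $z_i=1+x_i$. This turns objects of $\cS_n$ into Soergel bimodules over $\ZZ[z_1^{\pm1},\dots,z_n^{\pm1}]$. Their bounded homotopy category is monoidally equivalent to the universal monodromic Hecke category \cite[Theorem 6.28]{EE}; see also \cite[Section 8]{Tay}. Finally, extend coefficients to $k$ and pull back from $G/U$ to $G$. The last step changes the shift $[n]$ in Taylor's convolution to $[n+2\dim U]=[n^2]$.

\subsection{Filtrations and joint spectra}

Let $\cH$ be the space of increasing $\RR$-filtrations of $\CC^n$. A filtration is a partial flag together with an increasing sequence of real \emph{heights}, one for each graded piece. We topologize $\cH$ as a quotient of $G/B\times\{h_1\leq\dots\leq h_n\}$, so that $G$ acts continuously. For any Hermitian metric, the spectral theorem identifies $\cH$ with the space of Hermitian operators. Put
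\[
Y=\{(g,\xi)\in G\times\cH\mid g\xi=\xi\},\qquad Q=\CC^*\times\RR.
\]
The \emph{joint spectrum} $\spec\colon Y\to\Sym^nQ$ lists the eigenvalues of $g$ on the graded pieces of $\xi$, each paired with the height of its piece. It is continuous, as one sees after the proper surjective base change that refines $\xi$ to a $g$-invariant complete flag.

Let $M\subset Q$ be locally closed, and let $\sL$ be a local system on $M$ of free rank one modules over a $k$-algebra $\Lambda$. Since the rank is one, $\sL^{\boxtimes n}$ descends to a local system on $\Sym^nM$. Let $\sL^{(n)}$ be its extension by zero to $\Sym^nQ$. For a complex $K$ on $G$, define
\[
F_{M,\sL}(K)=\RG\big(Y;K\otimes\spec^*\sL^{(n)}\big)[n^2].
\]

We use two elementary tools. Call a finite partition of a space \emph{ordered} if its pieces are listed so that all initial unions are closed. Then $\RG$ of the space is an iterated extension of $\RG$ of the pieces. An ordered partition $M=\bigsqcup M_j$ induces one of $\Sym^nM$, with pieces $\prod_j\Sym^{\nu_j}M_j$ in decreasing lexicographic order. The second tool is a vanishing criterion.

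\begin{lem}\label{lem:escape}
Let $\sF$ be a bounded complex on a locally compact space $Z$. Let $\phi\colon Z\times[0,\infty)\to Z$ be a proper map with $\phi(-,0)=\mathrm{id}$. If the cohomology sheaves of $\sF$ are locally constant along each path $\phi(y,-)$, then $\RG(Z;\sF)=0$.
\end{lem}

\begin{proof}
The identity of $\RG(Z;\sF)$ factors through $\RG(Z\times[0,\infty);\phi^*\sF)$. This vanishes, by projecting to $Z$, because constant sheaves on $[0,\infty)$ have no compactly supported cohomology.
\end{proof}

\subsection{Towers}

We now describe the sets $M$. For $\zeta\in\CC^*$, write $(0,\zeta)$ for the open segment from $0$ to $\zeta$.

\begin{defn}
Choose radii $0<\rho_1<\dots<\rho_N$. For $2\leq i\leq N$, choose a nonempty finite set $Z_i$ on the circle of radius $\rho_{i-1}$, so that all points of $\bigcup Z_i$ have distinct arguments. Put $Z_1=\varnothing$ and $S_i=\{0<|\lambda|<\rho_i\}\setminus Z_i$. The associated \emph{tower} is
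\[
M=\bigcup_{i}S_i\times\{i\}\ \cup\ \bigcup_i\bigcup_{\zeta\in Z_i}(0,\zeta)\times(i-1,i]\ \subset\ Q.
\]
We call $S_i\times\{i\}$ the $i$th \emph{sheet}, and $(0,\zeta)\times(i-1,i]$ the \emph{wall} of $\zeta$.
\end{defn}

A wall hangs from a slit in sheet $i$, and is attached to sheet $i-1$ along a full radius. A tower is locally closed. Removing the slits from $S_i$ leaves an open annulus $A_i$, whose inclusion in $\CC^*$ is a homotopy equivalence. We get an ordered partition of $M$ by listing, for $i=1,\dots,N$, first the union of the walls of $Z_i$ and then $A_i\times\{i\}$.

The tower is homotopy equivalent to the disjoint union of its sheets with one edge attached for each wall. Hence $H_1(M;\ZZ)$ is free, and the cores of the $A_i$ together with small loops in the sheets around the points $\zeta$ are part of a basis. A local system $\sL$ has monodromies $\lambda_i$ and $u_\zeta$ around these loops, and they may be prescribed freely. The \emph{universal} local system is the tautological one over the Laurent polynomial ring $k[H_1(M;\ZZ)]$.

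Let $\hat M$ be the preimage of $M$ in the universal cover of $Q$. Put
\[
E(M,\sL)=H^2_c(\hat M;\sL),
\]
and let $z$ denote the action of the deck transformation.

\begin{lem}\label{lem:tower}
\begin{enumerate}[leftmargin=*]
\item The complex $\RG(\hat M;\sL)$ is concentrated in degree $2$. The module $E(M,\sL)$ is free of rank $N$, and $z$ acts by a triangular matrix with diagonal entries $\lambda_i$, for a suitable orientation of the cores.
\item Every nilpotent $e\in\g$ is conjugate to $z-1$, for some tower and some $\sL$ over $k$.
\item For the universal local system on any tower, $z$ is regular at every prime of height at most one.
\end{enumerate}
\end{lem}

\begin{proof}
In the ordered partition, the walls contribute nothing, since they are half-open in the vertical direction. The preimage of each $A_i$ is a plane, which contributes $\Lambda[-2]$. This proves (1).

Now let $\Lambda=k$. Suppose that all $\lambda_i=1$, and that each $Z_i$ contains at most one point with $u_\zeta\neq1$. Call $i$ a \emph{break} if $Z_i$ contains no such point. Divide $\{1,\dots,N\}$ into \emph{runs} of consecutive indices, starting a new run at each break. We claim that the Jordan blocks of $z-1$ have the lengths of the runs.

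The dual of $E(M,\sL)$ is the space of locally finite $2$-cycles on $\hat M$ with coefficients in $\sL^\vee$. Such a cycle consists of a flat section on each wall and on each region into which the edges of the walls cut the sheets. The cycle condition says that the jump across an edge equals, up to sign, the section on the wall attached there. Following the section once around $\zeta$ shows that the wall of $\zeta$ carries a unit times $u_\zeta-1$ times the section near $\zeta$. So cycles vanish on the walls hanging from a break, and the space of cycles is a $z$-invariant direct sum over runs. Working downward, each sheet adds at most one parameter. By (1), each summand therefore has dimension equal to the length of its run.

Consider a nonzero $z$-invariant cycle in one summand. It descends to $M$. Let $i$ be the highest sheet on which it is nonzero; it is then a nowhere vanishing flat section on $A_i$. If $i$ were not a break, exactly one wall hanging from sheet $i$ would carry a nonzero section. Along a circle near the outer boundary of sheet $i-1$, the cycle would then have exactly one nonzero jump. This is impossible since $\lambda_{i-1}=1$. Thus the cycle lies in the lowest sheet of its run. The invariants in each summand are one-dimensional, which proves the claim and (2).

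For (3), $z$ is regular wherever the $\lambda_i$ are distinct. The remaining primes of height at most one are the ideals $(\lambda_i-\lambda_j)$, which are prime because the $\lambda_i$ are distinct Laurent variables. Each lies in the maximal ideal of a local system as above with a single run. There $z$ is regular, and regularity is an open condition.
\end{proof}

\subsection{Realization of state spaces}

Fix a tower $M$ and a local system $\sL$ over $\Lambda$, and write $F=F_{M,\sL}$ and $E=E(M,\sL)$. We verify the two hypotheses of Proposition \ref{prop:rigid}.

\begin{lem}\label{lem:unit}
There is an isomorphism $F(\Delta_1)\cong E^{\otimes n}$, with $z_i$ acting by $z$ on the $i$th factor.
\end{lem}

\begin{proof}
Let $Y_B\subset Y$ be the part where $g\in B$. Recording the diagonal of $g$ and the joint spectrum gives a map $\pi\colon Y_B\to T\times\Sym^nQ$. Let $\nu\colon Q^n=T\times\RR^n\to T\times\Sym^nQ$ be the evident finite map. We claim that
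\begin{equation}\label{eq:push}
\pi_!k\cong\nu_*k[-2\dim U].
\end{equation}

Every filtration is $U$-conjugate to a unique diagonal one, with heights $h\in\RR^n$. For a face $\varphi$ of the arrangement $\{h_i=h_j\}$, the filtrations with $h\in\varphi$ form the product of $\varphi$ with a Schubert cell $C$ in a partial flag variety. These sets give an ordered partition of $\cH$, listed by $\dim\varphi$ and then by $\dim C$. The corresponding piece of $Y_B$ is
\[
\varphi\times\{(g,y)\in B\times C\mid gy=y\}\cong\varphi\times T\times\CC^{\dim U},
\]
and on it $\pi$ is the projection to $T\times\varphi$ followed by $\nu$. So $\pi_!k[2\dim U]$ is a sheaf $\sG$, which is an iterated extension of the sheaves $\nu_*k_{T\times\varphi}$.

Let $T^\circ\subset T$ be the set of elements with distinct entries, and let $j$ be the inclusion of $T^\circ\times\Sym^nQ$. In this paragraph $j_*$ is underived. Removing complex hypersurfaces does not disconnect a ball, so the map $\mathrm{id}\to j_*j^*$ is an isomorphism on $\nu_*k$ and on each $\nu_*k_{T\times\varphi}$. Since $j_*j^*$ is left exact, this property passes to extensions, and hence to $\sG$. Over $T^\circ$ we can write $g=utu^{-1}$ uniquely, and the $g$-invariant filtrations are the $u$-translates of the diagonal ones. So that part of $Y_B$ is $U\times T^\circ\times\RR^n$, and $j^*\sG\cong j^*\nu_*k$. Applying $j_*$ proves \eqref{eq:push}.

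The sheaf $\Delta_1[-n]$ on $B$ is pulled back from the $!$-pushforward of $k$ along the universal cover of $T$. The projection formula and \eqref{eq:push} give $F(\Delta_1)\cong\RG(\hat M^n;\sL^{\boxtimes n})[2n]$. Now apply the K\"unneth formula and Lemma \ref{lem:tower}(1).
\end{proof}

For a sequence $\mu=(\mu_1,\dots,\mu_N)$ of nonnegative integers with sum $n$, let $P_\mu\supset B$ be the parabolic subgroup of type $\mu$, and put
\[
\tilde G_\mu=\{(g,y)\in G\times G/P_\mu\mid gy=y\}.
\]
Let $\sL_i$ be the local system on $\CC^*$ extending $\sL|_{A_i}$. Let $\chi=\bigotimes_i\det_i^*\sL_i$ on $\tilde G_\mu$, where $\det_i$ is the determinant of $g$ on the $i$th graded piece of $y$.

\begin{lem}\label{lem:parabolic}
For a Bott--Samelson web $X$, the complex $\RG(\tilde G_\mu;\cK(X)\otimes\chi)[n^2]$ is a free $\Lambda$-module in degree zero. Its rank is the number of colorings of the closure of $X$ in which the color $i$ occurs $\mu_i$ times at the ends of $X$.
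\end{lem}

\begin{proof}
Write $P=P_\mu$ and $K=\cK(X)$, and regard $\chi$ also as a local system on $P$. For $w$ minimal in $wW_P$, we have $BwP\cong U_w\times wP$ for a subgroup $U_w\cong\CC^{|w|}$ of $U$. Let $D_w$ be the pullback of $\chi^{-1}$ to $BwP$, extended by zero to $G$ and shifted by $[|w|]$.

Let $v\in wW_P$. Multiplication maps the product of $P$ and the universal cover of $BvB$ onto $BwP$. This map is a right $P$-equivariant bundle with fiber $\CC^{|v|-|w|+\dim B}$. Since $2\dim B=n^2+n$, we obtain
\[
\Delta_v*D_1\cong D_w[\,|w|-|v|\,].
\]

Let $s$ be a simple reflection. If $swW_P=wW_P$, this formula gives $\Delta_s*D_w\cong D_w[-1]$. By Theorem \ref{thm:hecke}(2), $\Xi_s*D_w$ is then isomorphic to its own shift. It is bounded, so it is zero. Otherwise $sw$ is minimal in its coset. If $v$ is the shorter of $w$ and $sw$, then $D_{sv}\cong\Delta_s*D_v$. Hence $\Xi_s*D_w\cong\Xi_s*D_v$ is an extension of $D_w$ and $D_{sw}$.

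Identify $W/W_P$ with the words in $\{1,\dots,N\}$ of content $\mu$. The rule just obtained is the rule for coloring the web $b_i$: the two incoming colors must differ, and they may leave in either order. So $K*D_w$ is an iterated extension of complexes $D_v$, in which $D_w$ occurs once for each coloring of $X$ showing the word $w$ at both ends. The shifted stalk $(K*D_w)_w[-|w|]$ is therefore free of that rank, in degree zero.

Finally, partition $\tilde G_\mu$ by the Schubert cell of $y$. The piece indexed by $w$ is parametrized by $(u,g')\in U_w\times wPw^{-1}$, with $g=ug'u^{-1}$. The fiber computing the stalk $(K*D_w)_w$ has the same parametrization, with $g=g'u^{-1}$. Since $K$ is $U$-equivariant on both sides, the coefficients in both cases are $K\otimes\chi$ pulled back from $wPw^{-1}$. Thus the piece contributes exactly $(K*D_w)_w[-|w|]$, and the lemma follows by summing over $w$.
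\end{proof}

\begin{lem}\label{lem:rank}
For a Bott--Samelson web $X$, the complex $F(\cK(X))$ is a free $\Lambda$-module of rank $d(X)$ in degree zero.
\end{lem}

\begin{proof}
Partition $\spec^{-1}(\Sym^nM)$ using the ordered partition of $M$.

We first show that a piece contributes zero if it has at least one spectral point on the walls of some $Z_i$. It suffices to check this on the fiber over each $g\in G$. A $g$-invariant filtration is a direct sum of filtrations $\xi_\lambda$ of the generalized eigenspaces, which we may take to be orthogonal. For each eigenvalue $\lambda$ on a segment $(0,\zeta)$ with $\zeta\in Z_i$, move the heights $h\in(i-1,i]$ of $\xi_\lambda$ by
\[
h\longmapsto i-1+\exp(-t)\,(h-i+1),
\]
and leave all other heights fixed. Over such a $\lambda$, the tower has no heights in $(i,i+1)$. So this flow is given by continuous functional calculus on Hermitian operators, and it preserves the piece. It is proper, because it pushes the wall points uniformly toward the missing lower edges of the walls. Lemma \ref{lem:escape} applies.

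The remaining pieces are indexed by $\mu$. The piece $\mu$ is the open subset of $\tilde G_\mu$ where, for each $i$, the eigenvalues on the $i$th graded piece lie in $A_i$. On it, $\spec^*\sL^{(n)}\cong\chi$. By Lemma \ref{lem:parabolic}, it suffices to show that the complement in $\tilde G_\mu$ contributes zero.

Partition the $i$th copy of $\CC^*$ into the closed sets $O_i=\{|\lambda|\geq\rho_i\}$ and $\Sigma_i=\bigcup_{\zeta\in Z_i}(0,\zeta]$ and the open set $A_i$. Partition $\tilde G_\mu$ accordingly. On each piece, generalized eigenspaces refine $y$ continuously to a flag $y'$ with $3N$ steps. This identifies the piece with the space of pairs $(g,y')$ such that $gy'=y'$ and the eigenvalues on each step lie in its assigned set. In the complement, some nonzero step is assigned to an $O_i$ or a $\Sigma_i$.

Fix $y'$. It is a translate of a coordinate flag by some $u\in U$. So there is a one-parameter subgroup $\eta(t)$ of $uTu^{-1}\subset B$ which fixes $y'$, acts by $\exp(\pm t)$ on that step, and acts trivially on the others. Take the positive sign for $O_i$ and the negative sign for $\Sigma_i$. For $t\geq0$, the flow $g\mapsto\eta(t)g$ preserves the fiber over $y'$. It is proper, since the assigned set is closed and the determinant on that step tends uniformly to $\infty$ or to $0$. It preserves Bruhat cells, so the cohomology sheaves of $\cK(X)\otimes\chi$ are locally constant along it. Lemma \ref{lem:escape} completes the proof.
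\end{proof}

\begin{thm}\label{thm:model}
Let $M$ be a tower, $\sL$ a rank one local system over $k$, and $e$ the matrix of $z-1$ on $E(M,\sL)$. For bounded complexes $X$ over $\cS_n$, there are isomorphisms
\[
H^*F_{M,\sL}(\cK(X))\cong H^*\cP_e(X),
\]
natural with respect to chain maps.
\end{thm}

\begin{proof}
First replace $\sL$ by the universal local system. By Lemmas \ref{lem:tower}(3), \ref{lem:unit} and \ref{lem:rank}, the restriction of $F\circ\cK$ to $\cS_n$ satisfies the hypotheses of Proposition \ref{prop:rigid}. It is therefore isomorphic to $\cP_{z-1}$. Compactly supported cohomology commutes with derived change of coefficients, and all the modules involved are projective. So we may specialize to $\sL$, and obtain $F_{M,\sL}\circ\cK\cong\cP_e$ on $\cS_n$.

For a complex $X$, the filtration by homological degree gives a spectral sequence converging to $H^*F_{M,\sL}(\cK(X))$. Its first page has a single row, which is the complex $\cP_e(X)$.
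\end{proof}

\section{Cyclic actions and realization}

In this section we apply Smith theory to the functors $F_{M,\sL}$. Write $\ZZ_p=\ZZ/p\ZZ$. For a finite-dimensional $k[\ZZ_p]$-module $V$, let $\tau(V)$ be the number of its non-free indecomposable summands. Then $\tau(V)=\dim H^m(\ZZ_p;V)$ for every $m>0$. In particular, $\tau$ is subadditive in short exact sequences, and $\tau(V)\leq\dim V$.

\subsection{Fixed points}

We use the localization theorem in the following form; compare \cite{Tr}. Let $Z$ be a closed $\ZZ_p$-invariant subset of a manifold with a $\ZZ_p$-action, and let $\sF$ be a bounded equivariant complex on $Z$. Then restriction gives
\begin{equation}\label{eq:loc}
H^m\big(\ZZ_p;\RG(Z;\sF)\big)\cong H^m\big(\ZZ_p;\RG(Z^{\ZZ_p};\sF)\big)\qquad\text{for }m\gg0.
\end{equation}
Indeed, the relative term is the compactly supported cohomology of a bounded complex on $(Z\setminus Z^{\ZZ_p})/\ZZ_p$, and this space has finite cohomological dimension.

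Let $M$ be a tower and $\sL$ a rank one local system over $k$. Define $[p]\colon Q\to Q$ by $(\lambda,h)\mapsto(\lambda^p,h)$. Then $M'=[p]^{-1}M$ is again a tower. Since $k$ is perfect, there is a rank one local system $\sL'$ on $M'$ with $(\sL')^{\otimes p}\cong[p]^*\sL$.

\begin{lem}\label{lem:power}
If $z-1$ acts on $E(M,\sL)$ by a nilpotent matrix $e$, then it acts on $E(M',\sL')$ by a conjugate of $e^p$.
\end{lem}

\begin{proof}
The map $[p]$ identifies the infinite cyclic covers of $M'$ and $M$, and the deck transformation of the former becomes $z^p$. So the operator on $E(M',[p]^*\sL)$ is $(1+e)^p-1=e^p$. The local system $[p]^*\sL$ is obtained from $\sL'$ by applying the Frobenius automorphism of $k$, which does not change the Jordan type of a nilpotent operator.
\end{proof}

\begin{prop}\label{prop:smith}
Let $K$ be a bounded complex on $G$ for which $H=H^*F_{M,\sL}(K^{*p})$ and $H'=H^*F_{M',\sL'}(K)$ are finite-dimensional. Then $\ZZ_p$ acts on $H$, cyclically permuting the $p$ actions of $\End(K)$, and
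\[
\tau(H)\geq\dim H'.
\]
\end{prop}

\begin{proof}
With indices modulo $p$, let
\[
\tilde Y=\{(g_1,\dots,g_p,\xi_1,\dots,\xi_p)\in G^p\times\cH^p\mid g_i\xi_{i+1}=\xi_i\}.
\]
The map to $(g_1\cdots g_p,\xi_1)$ identifies $\tilde Y$ with $G^p\times_GY$. Let $\widetilde{\spec}$ be the joint spectrum of this pair. By base change, $F_{M,\sL}(K^{*p})$ is, up to shift,
\[
C=\RG\big(\tilde Y;K^{\boxtimes p}\otimes\widetilde{\spec}{}^*\sL^{(n)}\big).
\]
Rotating the indices replaces $(g_1\cdots g_p,\xi_1)$ by a conjugate pair, so $\widetilde{\spec}$ is invariant. The coefficient complex is therefore $\ZZ_p$-equivariant. This gives the action on $H$. It permutes the actions of $\End(K)$ because the symmetry of $\boxtimes$ is natural.

The fixed set of $\tilde Y$ is $Y$, and on it $\widetilde{\spec}=[p]\circ\spec$. So the coefficient complex restricts to $\sF^{\otimes p}$, where $\sF=K\otimes\spec^*(\sL')^{(n)}$. This identification is equivariant, since permutations act trivially on a tensor power of a line.

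The same equivariant complex is the restriction of $\sF^{\boxtimes p}$ to the fixed set of $Y^p$. Applying \eqref{eq:loc} to both $\tilde Y$ and $Y^p$, and then the K\"unneth formula, gives
\[
H^m(\ZZ_p;C)\cong H^m\big(\ZZ_p;\RG(Y;\sF)^{\otimes p}\big)\qquad\text{for }m\gg0.
\]
On the right we may replace $\RG(Y;\sF)$ by its cohomology. A homogeneous basis of that cohomology splits its $p$th tensor power into $\dim H'$ trivial modules and a free module. So the right side has dimension $\dim H'$. By the hypercohomology spectral sequence, the left side has dimension at most $\tau(H)$.
\end{proof}

\subsection{Removing multiplicities}

To treat colored strands we will split them into strands labeled $1$. This multiplies dimensions by a constant $c$ downstairs and by $c^p$ upstairs. The next lemma removes the discrepancy. Let $R_k=R\otimes k$, and let $R'\subset R_k$ be the invariants of a Young subgroup. Then $R_k$ is free over $R'$, say of rank $c$.

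\begin{lem}\label{lem:mult}
Let $H_0$ be a finite-dimensional $(R')^{\otimes p}$-module on which the augmentation ideal $\mathfrak m$ acts nilpotently. Suppose that $\ZZ_p$ acts on
\[
H=H_0\otimes_{(R')^{\otimes p}}R_k^{\otimes p},
\]
cyclically permuting the $p$ actions of $R_k$. Then $\tau(H)\leq c\dim H_0$.
\end{lem}

\begin{proof}
Let $\bar R=R_k\otimes_{R'}k$, which has dimension $c$. The finite filtration $\mathfrak m^jH$ is $\ZZ_p$-invariant. By flatness, its $j$th quotient is free over $\bar R^{\otimes p}$, of rank $r_j=\dim\mathfrak m^jH_0/\mathfrak m^{j+1}H_0$.

Filter this quotient by powers of the augmentation ideal of $\bar R^{\otimes p}$. The associated graded module is equivariantly isomorphic to $\bar R^{\otimes p}\otimes V_j$, for a representation $V_j$ of dimension $r_j$. Now $\bar R^{\otimes p}$ is the sum of $c$ trivial modules and a free module, so $\tau(\bar R^{\otimes p}\otimes V_j)=c\,\tau(V_j)\leq c\,r_j$. The lemma follows from subadditivity.
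\end{proof}

\section{Applications to Khovanov--Rozansky homology}

In this section we prove Theorem \ref{thm:submain} and show that the threshold in \eqref{eq:strong} is sharp for odd periods.

\subsection{Smith inequalities}

\begin{proof}[Proof of Theorem \ref{thm:submain}]
By passing through the intermediate covers, we may assume that $q=p$. Essential circles labeled $N$ do not affect $\KR_e$. So by Lemma \ref{lem:ladder} we may replace $L$ by a braid-like diagram, and $\tilde L$ by its $p$-fold cover. Cutting along a ray gives a bounded complex $C$ in some $\cB_n$, with the same labels at both ends, such that
\[
\KR_{e^p}(L)\cong H^*\cP_{e^p}(C),\qquad \KR_e(\tilde L)\cong H^*\cP_e(C^{\otimes p}).
\]

Let $R'\subset R_k$ be the partially symmetric subring given by the labels at the cut, and let $c$ be the rank of $R_k$ over it. Split every strand at both ends of $C$ into strands labeled $1$. This gives a complex $X$ over $\cS_n$. The closure of $X^{\otimes m}$ is the closure of $C^{\otimes m}$ with iterated digons inserted at its $m$ cuts. As a bimodule, the web inserted at each cut is the full polynomial ring. The digon relation therefore gives, for any matrix $e'$,
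\begin{equation}\label{eq:digon}
H^*\cP_{e'}(X^{\otimes m})\cong H^*\cP_{e'}(C^{\otimes m})\otimes_{(R')^{\otimes m}}R_k^{\otimes m}.
\end{equation}
Here the $i$th copy of $R_k$ acts by dots at the left end of the $i$th copy of $X$.

By Lemma \ref{lem:tower}(2), choose $(M,\sL)$ realizing $e$. Put $K=\cK(X)$, so that $K^{*p}\cong\cK(X^{\otimes p})$. By Theorem \ref{thm:model} and Lemma \ref{lem:power}, the spaces in Proposition \ref{prop:smith} are
\[
H\cong H^*\cP_e(X^{\otimes p}),\qquad H'\cong H^*\cP_{e^p}(X).
\]
The dots are chain endomorphisms of $X$, so the action of $\ZZ_p$ on $H$ permutes the $p$ actions of $R_k$. Each dot satisfies $x^N=0$ on $H$, because $e$ is nilpotent. By \eqref{eq:digon}, Lemma \ref{lem:mult} applies with $H_0=\KR_e(\tilde L)$. We conclude that
\[
c\dim\KR_{e^p}(L)=\dim H'\leq\tau(H)\leq c\dim\KR_e(\tilde L).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:sharp}
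Let $L$ be the uncolored closure of a $2$-braid with one crossing, so that its $q$-fold cover is $T(2,q)$ up to mirror image. For odd $q$ and $N\geq2$,
\[
\dim\KR_N(T(2,q);\f_p)\leq qN,\qquad \dim\AKR_N(L;\f_p)\geq N^2.
\]
Thus, for odd $q=p^r$, inequality \eqref{eq:strong} fails for this link when $q<N$, and is an equality when $q=N$.
\end{prop}

\begin{proof}
Integrally, $\KR_N(T(2,q))$ is the cohomology of the disjoint union of $\CC P^{N-1}$ and $(q-1)/2$ copies of its unit tangent bundle \cite{W2}. A sphere bundle over $\CC P^{N-1}$ has total mod $p$ Betti number at most $2N$. This gives the first bound.

Put $V=k^N$. By the digon relation and Proposition \ref{prop:P}, the annular complex of $L$ has the two terms $V\otimes V$ and $(\bigwedge^2V)^{\oplus2}$. The two components of the differential are a rotationally symmetric split or merge, carrying no dot and one dot respectively. The dotted component vanishes at $e=0$. So the differential has rank at most $\binom N2$, and the homology has dimension at least $N^2$.
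\end{proof}

\subsection{Questions}

\begin{enumerate}[leftmargin=*,label=(q-\arabic*)]
\item The substitution $z_i=1+x_i$ destroys the quantum grading. Does Theorem \ref{thm:submain} have a graded refinement, as it does for $N=2$ in \cite{SZ}?
\item Does the action in Proposition \ref{prop:smith} agree, for braid closures, with the one constructed in \cite{BPY}?
\item Can the spaces $\spec^{-1}(\Sym^nM)$ be used to refine $\KR_N$ to a stable homotopy type?
\end{enumerate}

\end{document}
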